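\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\h}{\mathbf{h}}
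\newcommand{\ba}{\mathbf{a}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Weyl's theorem for forms in many variables]{Weyl's equidistribution theorem\\ for forms in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which real polynomials are equidistributed modulo one on the integer solutions of a system of equations $F_i(\x)=N_i$, where the $F_i$ are forms of sufficiently large rank. The rank required is independent of the degree of the polynomial, and the forms may be definite. The proof combines the circle method with measure rigidity for rational rotations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}\label{s:intro}

By a theorem of Weyl \cite{weyl}, a real polynomial $g(\x)$ is equidistributed modulo one on $\ZZ^n$ as soon as one of its non-constant coefficients is irrational. We shall study the same question when $\x$ is restricted to the integer solutions of a system
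\begin{equation}\label{sys}
F_1(\x)=N_1,\quad\dots,\quad F_R(\x)=N_R,
\end{equation}
in which the $F_i$ are integral forms. The case of one definite form is the easiest to state.

\begin{theorem}\label{t:definite}
For each $d\ge2$ there is an integer $n_0(d)$ with the following property. Let $F$ be a nonsingular positive definite integral form of degree $d$ in $n\ge n_0(d)$ variables. Let $g$ be a real polynomial of any positive degree, whose leading form is not congruent modulo $F$ to a form with rational coefficients. Then the numbers
\[g(\x),\qquad(\x\in\ZZ^n,\ F(\x)=N),\]
become equidistributed modulo one as $N\to\infty$ through the integers represented by $F$. The same holds for $g+g_0$, for any $g_0\in\QQ[\x]$.
\end{theorem}

The point is that $n_0(d)$ does not depend on $g$. With $F$ fixed one may take $g=\alpha x_1^k$ or $g=\alpha(x_1\cdots x_n)^k$, for every irrational $\alpha$ and every $k\ge1$.

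For linear $g$ the question was answered by Magyar \cite{mag02}, who went on to prove a pointwise ergodic theorem. Chow \cite[Theorem~1.3]{chow} has treated linear forms on the zeros of a cubic form whose $h$-invariant exceeds $16$. Both authors apply the circle method to the sums $\sum e(\alpha F(\x)+g(\x))$. When $k=\deg g$ is smaller than $d$, Weyl differencing removes $g$ and the usual minor arc bounds survive. When $k>d$ it removes $F$ instead. The estimates of Birch \cite{birch}, Schmidt \cite{schmidt}, and Browning and Heath-Brown \cite{bhb} then need the leading form of $g$ to have a rank which is exponential in $k$.

One may also difference inside the variety. In this way Sun \cite{sun} proved an analogue of Weyl's theorem for spheres in $\mathbb{F}_p^n$, subject to $n\ge k+13$. Over the integers some such condition is inherent in the method, because the edges of a parallelepiped inscribed in a sphere are mutually orthogonal. Nor can one restrict $g$ to lines, since the real locus of $F=N$ is compact. We know of no published result which allows a general form $F$ together with a degree $k$ that is large in terms of $n$.

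Our main result deals with systems, and is uniform in the coefficients of $g$. For a form $f$ of degree at least $2$, let $\rho(f)$ be the codimension of the complex variety $\nabla f=\mathbf 0$. Let $\F=(F_1,\dots,F_R)$ be a system of forms of degrees $d_1,\dots,d_R\in[2,D]$, and put $\cD=d_1+\dots+d_R$. We define the \emph{rank} $\rho(\F)$ to be the least value of $\rho(f)$, as $f$ runs over the non-trivial complex linear combinations of members of $\F$ having a common degree. Thus one nonsingular form has rank $n$. We write
\[X(P,\N)=\{\x\in\ZZ^n:\ |\x|\le P,\ \F(\x)=\N\}.\]
If the rank is large then $\#X(P,\N)\ll P^{n-\cD}$, uniformly in $\N$.

There are four evident sources of bias in the distribution of $g$ on this set. We say that a polynomial $g$ of degree at most $k$ is \emph{$C$-structured} on $X(P,\N)$ if
\begin{equation}\label{struct}
g(\x)=c+\frac{a(\x)}{q}+s(\x/P)+\sum_{i=1}^Rb_i(\x)(F_i(\x)-N_i),
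\end{equation}
with every term of degree at most $k$. Here $c\in\RR$, $q\le C$ is a positive integer, $a\in\ZZ[\x]$, $s,b_i\in\RR[\x]$, and the coefficients of $s$ have modulus at most $C$. We show that there are no other sources.

\begin{theorem}\label{t:main}
For any $D$ and $R$ there is an integer $\rho_0(D,R)$ with the following property. Let $\F$ be a system of integral forms as above, with $\rho(\F)\ge\rho_0(D,R)$. Then for every $k\in\NN$ and $\delta>0$ there is a constant $C=C(\F,k,\delta)$ such that, if $P\ge1$, $\N\in\ZZ^R$, and $g$ is a real polynomial of degree at most $k$ with
\[\Big|\sum_{\x\in X(P,\N)}e(g(\x))\Big|\ge\delta P^{n-\cD},\]
then $g$ is $C$-structured on $X(P,\N)$.
\end{theorem}

On a fixed variety we get the exact counterpart of Weyl's criterion.

\begin{theorem}\label{t:fixed}
Let $\rho(\F)\ge\rho_0(D,R)$ and fix $\N\in\ZZ^R$. Suppose that $\F$ has a nonsingular real zero, and that \eqref{sys} has a nonsingular solution in $\ZZ_p^n$ for every prime $p$. Then a real polynomial $g$ is equidistributed modulo one on $X(P,\N)$, as $P\to\infty$, if and only if
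\[g\notin\RR+\QQ[\x]+(F_1-N_1,\dots,F_R-N_R).\]
\end{theorem}

We record two consequences, the first of which makes no mention of equations.

\begin{corollary}\label{c:smooth}
Let $V\subsetneq\PP^{n-1}$ be a smooth, geometrically integral variety over $\QQ$, not contained in a hyperplane, with $V(\QQ)\ne\emptyset$. Suppose that $\dim V$ is large enough in terms of $\deg V$. Order the integer points of the affine cone over $V$ by $|\x|$. Then the values of any real polynomial at these points are either equidistributed modulo one, or finite in number modulo one.
\end{corollary}

Indeed, it is shown in \cite[\S\S1 and 3]{bhb}, using work of Bertram, Ein and Lazarsfeld \cite{bel}, that $V$ is defined by a nonsingular system of integral forms with $\cD\le\deg V$. By \cite[Lemma~3.1]{bhb} the system can be chosen to have rank at least $n-R+1$. A rational point supplies the local solutions, and Theorem~\ref{t:fixed} applies with $\N=\mathbf0$.

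\begin{corollary}\label{c:erg}
Let $F$ be as in Theorem~\ref{t:definite}. Let $\mathbf p=(p_1,\dots,p_l)$ consist of non-constant integral forms, of any degrees, which are linearly independent modulo $F$. Let $N\to\infty$ through the integers represented by $F$.
\begin{enumerate}
\item[(i)] If $T$ is a measure preserving action of $\ZZ^l$ on a probability space, and every subgroup of finite index acts ergodically, then $\EE_{F(\x)=N}\,f\circ T^{\mathbf p(\x)}\to\int f$ in $L^2$, for each $f\in L^2$.
\item[(ii)] If $A\subseteq\ZZ^l$ has upper Banach density $\delta>0$, there is a $q\in\NN$ such that, for all large $N$, we have $q\mathbf p(\x)\in A-A$ for a proportion at least $\delta/2$ of the solutions of $F(\x)=N$.
\end{enumerate}
\end{corollary}

For $\mathbf p(\x)=\x$, results of this kind are due to Magyar \cite{mag02,mag08}. To prove the corollary let $\theta\in\RR^l\setminus\QQ^l$, and discard from $\theta\cdot\mathbf p$ the terms with $\theta_j\in\QQ$. What remains satisfies the hypothesis of Theorem~\ref{t:definite}, whence
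\begin{equation}\label{decay}
\EE_{F(\x)=N}\,e(\theta\cdot\mathbf p(\x))\to0.
\end{equation}
Part (i) follows from the spectral theorem. For part (ii), Furstenberg's correspondence principle gives a finite positive measure $\sigma$ on $(\RR/\ZZ)^l$, with $\sigma(\{0\})\ge\delta^2$, whose Fourier coefficients lie in $[0,\delta]$ and vanish outside $A-A$. Choose $q$ so that the rational points not annihilated by $q$ have mass at most $\delta^2/4$. By \eqref{decay}, the mean of $\widehat\sigma(q\mathbf p(\x))$ is at least $3\delta^2/4-o(1)$, which suffices.

\medskip

Let us finish with some remarks on the hypotheses. In Theorem~\ref{t:definite} it is not enough for $g$ to have an irrational coefficient. If $F$ is a sum of squares and $g=\alpha x_1F$, then $\|g(\x)\|\le N^{-1/2}$ on the whole sphere whenever $\|\alpha N\|\le1/N$. Some lower bound for $n$ is also needed, since $4^j$ has only $24$ representations as a sum of four squares for $j\ge1$. Our value \eqref{rho0} for $\rho_0$ is effective, but it is large, mainly because we need $p$-adic lines through a general point. On the other hand, the proof gives no bound for the constant $C$ in Theorem~\ref{t:main}, and so no rate of equidistribution. We expect that $C$ can be taken to be a power of $2/\delta$, but we do not prove this.

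\begin{notation}
We write $e(t)=e^{2\pi\ii t}$, $\|t\|$ for the distance from $t$ to $\ZZ$, and $|\x|$ for the sup-norm. The symbol $\EE$ denotes an average over a finite set. We put $K=\QQ(\ii)$ and $\fo=\ZZ[\ii]$, so that the characters of $\CC/\fo$ are the maps $\beta\mapsto e(\re(m\beta))$ with $m\in\fo$. Places of $\QQ$ are denoted by $v$, and we set $\ZZ_\infty=\RR$.
\end{notation}

\section{Overview of the paper}\label{s:overview}

Let $\cA=\RR\times\prod_p\ZZ_p$, with its usual Haar measure. For $\x\in\ZZ^n$ and $\N\in\ZZ^R$ we set
\[\x_P=(\x/P,\x)\in\cA^n,\qquad \N_P=\big((N_iP^{-d_i})_{i\le R},\N\big)\in\cA^R.\]
Throughout, $P$ runs through a sequence tending to infinity, and $\N$ varies with $P$ in such a way that $\N_P$ tends to a limit $\nu$. We study the measures
\[\mu_P=P^{\cD-n}\sum_{\substack{\x\in\ZZ^n\\ \F(\x)=\N}}\delta_{\x_P}\]
on $\cA^n$. For a function $f$ on $\ZZ^n$ we write $f\mu_P$ for the same sum weighted by $f(\x)$. Convergence of measures always means convergence against functions in $C_c$, the space of continuous functions of compact support.

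We shall test the leading form of $g$ by evaluating it at Gaussian zeros of $\F$. Define forms $F_{i,j}$ by
\[F_i(\x+t\z)=\sum_{j=0}^{d_i}t^jF_{i,j}(\x;\z).\]
For $\h\in\CC^n$ let $\F^{\h}$ be the system of forms $F_{i,j}(\h;\z)$ in $\z$, for $i\le R$ and $2\le j\le d_i$. It includes the forms $F_i(\z)$. We call $\h$ \emph{good} if
\[\h\in\fo^n,\qquad\F(\h)=\mathbf0,\qquad\rho(\F^{\h})\ge\rho(\F)-2R.\]
Given $k$, a sequence $\gamma_P\in\CC$ is \emph{major} if there is a $q\in\NN$ such that $q\gamma_P\in\fo+O(P^{-k})$ along some subsequence. Otherwise it is \emph{minor}. All three theorems will follow from the next result.

\begin{proposition}\label{p:key}
Let $\rho(\F)\ge\rho_0(D,R)$ and $k\ge1$. Let $g_P$ be real polynomials of degree at most $k$, with homogeneous parts $G_P$ of degree $k$. If $G_P(\h)$ is minor for some good $\h$, then $e(g_P)\mu_P\to0$.
\end{proposition}

The plan is to cover the variety \eqref{sys} by circles
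\[\x=\y+w\z+\bar w\bar\z,\qquad(w\in\fo,\ |w|^2=M),\]
with $M$ fixed. On such a circle $g$ is the real part of a polynomial in $w$, with leading coefficient $2G(\z)$. In Section~\ref{s:circle} we show that for most values of this coefficient there is cancellation along the circle, whatever the other coefficients may be. The degree $k$ affects the choice of $M$, but it does not affect the number of equations which a circle has to satisfy. This is why $\rho_0$ is independent of $k$.

We then need $G(\z)$ to be equidistributed modulo $\fo$. To arrange this we use only those circles for which $\F$ vanishes on the span of $\z$ and $\h$. The set of such $\z$ is invariant under translation by $\h$, so that Weyl's inequality in one variable applies. The price is that the equations have differing degrees, even when $R=1$, and we count their solutions by means of the work of Browning and Heath-Brown \cite{bhb}.

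Section~\ref{s:geom} collects facts about rank. In Section~\ref{s:count} we describe the limit of $\mu_P$ and show how to transfer information from one variety to another. The family of circles is studied globally in Section~\ref{s:family} and locally in Section~\ref{s:local}. The proofs are completed in Section~\ref{s:proof}.

\section{Geometric considerations}\label{s:geom}

In this section $\F$ is any system of $R$ forms of degrees at least $2$, and $\rho=\rho(\F)$.

\begin{lemma}\label{l:rank}
Let $f$ be a form of degree at least $2$. Then $\rho(f)\ge\rho(f\circ L)$ for any linear map $L$, and $\rho(f|_U)\ge\rho(f)-2c$ for any subspace $U$ of codimension $c$.
\end{lemma}

\begin{proof}
Let $Z$ be the cone $\nabla f=\mathbf0$. Then $L^{-1}(Z)$ has codimension at most $\rho(f)$, and $\nabla(f\circ L)$ vanishes on it. For the second claim, $Z\cap U$ is cut out of the cone $Z'=\{\nabla(f|_U)=\mathbf0\}$ by $c$ further forms. Hence $\dim Z'\le\dim Z+c$.
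\end{proof}

We shall use the following remark, which comes from intersecting with the hyperplane at infinity. The zero set of some polynomials of degree at most $j$, where $j\ge1$, has dimension no greater than the zero set of their homogeneous parts of degree $j$.

Let $\Sigma(\F)$ be the set where $\nabla F_1,\dots,\nabla F_R$ are linearly dependent.

\begin{lemma}\label{l:sigma}
The set $\Sigma(\F)$ has codimension greater than $\rho-R$. If $\rho>2R$ then every non-empty fibre of $\F$ is reduced, of pure dimension $n-R$, and has no component contained in an affine hyperplane.
\end{lemma}

\begin{proof}
For fixed $\lambda\ne\mathbf0$ the variety $\sum\lambda_i\nabla F_i=\mathbf0$ has dimension at most $n-\rho$, by the remark. Letting $\lambda$ vary in $\PP^{R-1}$ gives the first claim. Each component of a fibre has dimension at least $n-R$, and so is not contained in $\Sigma(\F)$. The fibre is therefore a generically smooth complete intersection, and hence is reduced. Finally, the same argument shows that a fixed non-zero vector lies in the span of the $\nabla F_i$ only on a set of dimension at most $n-\rho+R<n-R$. This gives the last claim.
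\end{proof}

\begin{lemma}\label{l:bad}
The points $\h\in\CC^n$ with $\rho(\F^{\h})<\rho-2R$ lie in a closed cone of dimension less than $n-R$.
\end{lemma}

\begin{proof}
The condition is invariant under scaling. Fix $j\ge2$, and let $I$ be the variety of triples $([\lambda],\h,\z)$ with
\[\sum_{i:\,d_i\ge j}\lambda_i\nabla_{\z}F_{i,j}(\h;\z)=\mathbf0.\]
Fix $\lambda$, let $d$ be the largest $d_i$ with $\lambda_i\ne0$, and put $f=\sum_{d_i=d}\lambda_iF_i$. The part of the left hand side of degree $d-1$ in $(\h,\z)$ becomes $\binom{d-1}{j-1}\nabla f(\z)$ on the diagonal $\h=\z$. Its zero set thus has dimension at most $2n-\rho$. It follows that $\dim I<2n-\rho+R$.

If a non-trivial combination of the forms of degree $j$ in $\F^{\h}$ has rank below $\rho-2R$, then the fibre of $I$ over $\h$ has dimension greater than $n-\rho+2R$. The lemma follows.
\end{proof}

\begin{lemma}\label{l:brauer}
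There is an integer $\rho_2(D,S)$ with the following property. Let $\LL$ be $\CC$, or an extension of some $\QQ_p$ of degree at most $2$. Suppose we have at most $S$ forms over $\LL$, of degrees between $1$ and $D$, whose singular common zeros form a set of codimension at least $\rho_2(D,S)$. Then they have a nonsingular common zero over $\LL$.
\end{lemma}

\begin{proof}
Wooley \cite{wooley}, making a theorem of Brauer explicit, showed that $r$ forms of degree $d$ over $\QQ_p$ have a non-trivial common zero if there are more than $(rd^2)^{2^{d-1}}$ variables. On separating components over $\QQ_p$ and taking powers, we can apply this with $r=2S$ and $d=D!$. Thus for a suitable $\rho_2$ our forms have a non-trivial zero in every $\LL$-subspace of dimension $\rho_2$. A general such subspace contains no non-trivial singular zero.
\end{proof}

\section{Counting solutions}\label{s:count}

Put $\rho_1(D,R)=R^2D^22^D$. We call a system of $R$ integral forms, of degrees in $[2,D]$, \emph{regular} if its rank is at least $\rho_1(D,R)$. We include the empty system, for which the next lemma holds with $\mu_\nu$ equal to Haar measure.

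\begin{lemma}\label{l:HL}
Let $\F$ be regular. There are Radon measures $\mu_\nu$ on $\cA^n$, for $\nu\in\cA^R$, with the following properties.
\begin{enumerate}
\item[(a)] For $\psi\in C_c(\cA^n)$ the function $\nu\mapsto\mu_\nu(\psi)$ is continuous, and is the density of the push-forward $\F_*(\psi\dd\x)$.
\item[(b)] If $\N_P\to\nu$ then $\mu_P\to\mu_\nu$.
\item[(c)] We have $\mu_\nu=\prod_v\mu_{\nu,v}$, where $\mu_{\nu,v}$ is supported on the solutions of $\F(\x)=\nu_v$ in $\ZZ_v^n$, and $\sum_p|\mu_{\nu,p}(\ZZ_p^n)-1|<\infty$. At solutions outside $\Sigma(\F)$ the measure $\mu_{\nu,v}$ has a positive continuous density in local coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $\psi$ be the indicator function of the product of a real box and a residue class. After rescaling $P$ the box lies in $[-1,1]^n$. We have
\[\mu_P(\psi)=P^{\cD-n}\int_{[0,1]^R}S(\alpha)e(-\alpha\cdot\N)\dd\alpha,
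\qquad S(\alpha)=\sum_{\x}\psi(\x_P)e(\alpha\cdot\F(\x)).\]
Let $\Xi(\gamma,\ba/q)$ be the Fourier transform of $\F_*(\psi\dd\x)$, a function on the dual $\RR^R\times(\QQ/\ZZ)^R$ of $\cA^R$. It is the product of the usual oscillatory integral and the normalised complete exponential sum.

We quote three facts from Browning and Heath-Brown \cite{bhb}. Their invariants $B_d$ satisfy $n-B_d>\rho(\F)-R$, so their hypotheses hold by \cite[Corollary~1.3 and Theorem~1.6]{bhb}. Define major arcs by $\alpha_i=a_i/q+\gamma_iP^{-d_i}$ with $q,|\gamma|\le P^{1/(2R+4)}$.
\begin{itemize}
\item The integral of $|S(\alpha)|$ over the minor arcs is $o(P^{n-\cD})$ \cite[\S7]{bhb}.
\item The integral of $|S(\alpha)-P^n\Xi(\gamma,\ba/q)|$ over the major arcs is $o(P^{n-\cD})$ \cite[\S8]{bhb}.
\item We have $\sum_{\ba/q}\int|\Xi(\gamma,\ba/q)|\dd\gamma<\infty$ \cite[Lemma~8.1 and its proof]{bhb}.
\end{itemize}
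Since these are bounds for absolute values, they are unaffected by the factor $e(-\alpha\cdot\N)$. By Fourier inversion, $\F_*(\psi\dd\x)$ has a bounded continuous density, and $\mu_P(\psi)$ differs from its value at $\N_P$ by $o(1)$, uniformly in $\N$.

Any $\psi\in C_c$ is a uniform limit of linear combinations of such indicator functions, supported in a fixed box. By positivity and the Riesz representation theorem we obtain (a) and (b). The Chinese remainder theorem factorises $\Xi$ over the places, and its absolute summability gives the product in (c). Each $\mu_{\nu,v}$ has the local analogue of property (a). The statements about its support and density follow from this, the latter by taking the $F_i$ as coordinates.
\end{proof}

The next lemma is proved by the familiar device of computing a variance. It says that the size of a fibre is determined, in mean square, by local data.

\begin{lemma}\label{l:transfer}
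Let $\F(\x)$ and $\E(\x,\y)$ be systems of forms such that
\[\F(\x),\qquad(\F(\x),\E(\x,\y)),\qquad(\F(\x),\E(\x,\y),\E(\x,\y'))\]
are all regular. Let $(\N,\N')_P\to(\nu,\nu')$, and let $\mu_P\to\mu$ and $\kappa_P\to\kappa$ be the measures attached to the first two systems. Put $\pi(\x,\y)=\x$.
\begin{enumerate}
\item[(i)] If $\mu(B)=0$ then $\kappa(\pi^{-1}B)=0$.
\item[(ii)] If $|f_P|\le1$ and $f_P\mu_P\to\phi\mu$, then $(f_P\circ\pi)\kappa_P\to(\phi\circ\pi)\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a real function $\psi(\x,\y)$ in $C_c$, and define $u_P$ by $\pi_*(\psi\kappa_P)=u_P\mu_P$. Let $\omega\ge0$ be continuous, of integral $1$, and supported in a small neighbourhood of $\nu'$. Set
\[u_\omega(\x)=\int\psi(\x,\y)\,\omega(\E(\x,\y))\dd\y,\]
which lies in $C_c$. Let $\Delta$ be the continuous density of the push-forward of $\psi(\x,\y)\psi(\x,\y')\dd\x\dd\y\dd\y'$ under the third system. We apply Lemma~\ref{l:HL} to the three systems, in reverse order. Since a continuous density is unique, we find that
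\begin{align*}
\mu_P(u_P^2)&\to\Delta(\nu,\nu',\nu'),\\
\mu_P(u_Pu_\omega)=\kappa_P(\psi u_\omega)&\to\int\Delta(\nu,\nu',b')\,\omega(b')\dd b',\\
\mu_P(u_\omega^2)&\to\iint\Delta(\nu,b,b')\,\omega(b)\omega(b')\dd b\dd b'.
\end{align*}
Thus $\mu_P(|u_P-u_\omega|^2)\to\ve_\omega^2$, say, where $\ve_\omega\to0$ as the support of $\omega$ shrinks.

For $a\in C_c(\cA^n)$, Cauchy's inequality now gives
\[|\kappa(a\psi)-\mu(au_\omega)|\le\ve_\omega\|a\|_{L^2(\mu)}.\]
Hence $\pi_*(\psi\kappa)=u\mu$ for some $u$ with $\|u-u_\omega\|_{L^2(\mu)}\le\ve_\omega$. This proves (i). The functions $u_P,u_\omega,u$ are supported in one compact set, so
\[\mu_P(f_Pu_P)=\mu(\phi u_\omega)+O(\ve_\omega)+o(1)=\mu(\phi u)+O(\ve_\omega)+o(1),\]
which proves (ii).
\end{proof}

From now on $\F$ is the system in \eqref{sys}, and we assume that $\rho=\rho(\F)$ is at least
\begin{equation}\label{rho0}
\rho_0(D,R)=\rho_1(D,8DR)+\rho_2(D,2DR)+10DR.
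\end{equation}
We write $\mu=\prod_v\mu_v$ for the limit of $\mu_P$.

\begin{lemma}\label{l:null}
Suppose that $\mu\ne0$. Then any subvariety of dimension less than $n-R$, defined over $\overline{\QQ}_v$, is null for $\mu_v$.
\end{lemma}

\begin{proof}
Outside $\Sigma=\Sigma(\F)$ this is clear from Lemma~\ref{l:HL}(c), so we need only show that $\Sigma$ is null. Put $m=\rho_1(D,2R)+R$. For each degree $d$, write $f_\lambda=\sum_{d_i=d}\lambda_iF_i$. The pairs $([\lambda],\x)$ with $\nabla f_\lambda(\x)=\mathbf0$ have codimension at least $\rho\ge m$. We may therefore choose $\ba_1,\dots,\ba_m\in\ZZ^n$ in turn so that, for every $d$, the conditions $\nabla f_\lambda(\x)\cdot\ba_j=0$ for $j\le m$ define a set of pairs of codimension at least $m$. For each fixed $\lambda$ they then define a set of codimension greater than $m-R$.

Put $L\y=\sum y_j\ba_j$. By considering the derivatives in $\y$ or $\y'$ we see that the system $(\F(\x+L\y),\F(\x+L\y'))$ has rank greater than $m-R$, and so is regular. We apply Lemma~\ref{l:transfer}(i) with the empty system as base and $\E=\F(\x+L\y)$. In the coordinates $(\x+L\y,\y)$ the measure $\kappa$ is the product of $\mu$ and Haar measure. By Lemma~\ref{l:sigma} we have $\dim\Sigma+m<n$. Hence the set of $\x$ whose $v$-component lies in $\Sigma+\operatorname{im}L$ has Haar measure zero. Its inverse image contains all points for which the $v$-component of $\x+L\y$ lies in $\Sigma$, and the result follows.
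\end{proof}

Together with Lemma~\ref{l:sigma}, this shows that $\mu$ gives no mass to the boundary of the real box $[-1,1]^n$. Consequently
\begin{equation}\label{sharp}
e(g_P)\mu_P\to0\quad\Longrightarrow\quad\sum_{\x\in X(P,\N)}e(g_P(\x))=o(P^{n-\cD}).
\end{equation}

We also need to know that good points are plentiful.

\begin{lemma}\label{l:good}
Let $k\in\NN$. There are good points $\h_1,\dots,\h_m$ and an $\RR$-linear map $\mathcal L$ from $\CC^m$ to the real forms of degree $k$, taking $K^m$ to rational forms, such that
\[G-\mathcal L(G(\h_1),\dots,G(\h_m))\in(F_1,\dots,F_R)\]
for every real form $G$ of degree $k$.
\end{lemma}

\begin{proof}
The real and imaginary parts of $\F$ form a system on $\fo^n\cong\ZZ^{2n}$. Over $\CC$ it is equivalent to $(\F(\z),\F(\z'))$, so it is regular by Lemma~\ref{l:rank}. By Lemmas~\ref{l:sigma} and~\ref{l:brauer} it has a nonsingular zero over each $\ZZ_p$. Lemma~\ref{l:HL} then shows that every nonsingular complex zero of $\F$ is a limit of points $\h/P$, with $\h\in\fo^n$ and $\F(\h)=\mathbf0$.

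In view of Lemma~\ref{l:bad}, a form vanishing at all good points vanishes on a dense subset of $\F=\mathbf0$. By Lemma~\ref{l:sigma} it lies in $(F_1,\dots,F_R)$. In degree $k$, finitely many good points suffice for this conclusion. Let $\mathrm{ev}$ be the evaluation map from rational forms of degree $k$ to $K^m$. We choose a $\QQ$-linear map $\mathcal L$ with $\mathrm{ev}\circ\mathcal L\circ\mathrm{ev}=\mathrm{ev}$, and extend scalars to $\RR$.
\end{proof}

\section{Exponential sums on a circle}\label{s:circle}

This section is independent of $\F$. Fix $k\ge1$. For a finite set $W\subset\fo$ and $\beta\in\CC/\fo$, put
\[\Psi_W(\beta)=\max_{\beta_1,\dots,\beta_{k-1}\in\CC/\fo}
\Big|\EE_{w\in W}\,e\big(\re(\beta w^k+\beta_{k-1}w^{k-1}+\dots+\beta_1w)\big)\Big|.\]
This is a continuous function of $\beta$, and our aim is the following bound.

\begin{lemma}\label{l:circle}
For every $\ve>0$ there is a finite non-empty set $W$ of non-zero Gaussian integers, all of the same norm, with $\int_{\CC/\fo}\Psi_W(\beta)\dd\beta<\ve$.
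\end{lemma}

We shall use a theorem of Einsiedler and Lindenstrauss \cite[Theorem~1.3]{EL}. A \emph{solenoid} is a compact connected abelian group whose dual embeds in some $\QQ^m$. An action is \emph{virtually cyclic} if a subgroup of finite index acts through the powers of a single element.

\begin{lemma}[Einsiedler--Lindenstrauss]\label{l:EL}
Let $T$ be an action of $\ZZ^2$ by automorphisms of a solenoid $\Omega$, with no virtually cyclic factors. Let $\lambda$ be an invariant ergodic probability measure. Then there is a subgroup $\Gamma\subseteq\ZZ^2$ of finite index such that $\lambda$ is the average of finitely many $\Gamma$-invariant probability measures $\lambda_j$ of the following kind. Each $\lambda_j$ is invariant under translation by a closed $\Gamma$-invariant subgroup $\Omega_j$, and each $T^{\ba}$ with $\ba\in\Gamma$ has zero entropy on $\Omega/\Omega_j$ for the image of $\lambda_j$.
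\end{lemma}

We apply this to the rotations
\[\zeta_1=\frac{2+\ii}{2-\ii},\qquad\zeta_2=\frac{3+2\ii}{3-2\ii}.\]
The topological dynamics of such a pair was used by Manners \cite{manners} in solving the pyjama problem. Write $\zeta^{\ba}=\zeta_1^{a_1}\zeta_2^{a_2}$. By unique factorisation, $\zeta^{\ba}$ is not an algebraic integer if $\ba\ne\mathbf0$, and in particular it is not a root of unity.

Let $\fr=\fo[1/65]$, and let $\Omega=\widehat{\fr}^{\,k}$ be the solenoid of $k$-tuples $\chi=(\chi_1,\dots,\chi_k)$ of additive characters of $\fr$. Let $T^{\ba}$ replace $\chi_l(\cdot)$ by $\chi_l(\zeta^{l\ba}\,\cdot)$ for each $l$. Finally put
\[\Phi(\chi)=\chi_1(1)\cdots\chi_k(1),\qquad\Phi_J=\EE_{0\le a_1,a_2<J}\,\Phi\circ T^{\ba}.\]

\begin{lemma}\label{l:disjoint}
Let $\lambda$ be a $T$-invariant probability measure on $\Omega$ whose last marginal is Haar measure. Then $\int|\Phi_J|\dd\lambda\to0$ as $J\to\infty$.
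\end{lemma}

\begin{proof}
Every $T^{\ba}$ with $\ba\ne\mathbf0$ is ergodic for Haar measure on the last factor. Hence almost every ergodic component of $\lambda$ again has Haar measure as its last marginal. By the ergodic theorem it is enough to show that $\int\Phi\dd\lambda=0$ when $\lambda$ is ergodic.

A non-trivial factor of $\Omega$ is dual to a non-zero invariant subgroup of $\fr^k$. The group $\ZZ^2$ acts faithfully on any such subgroup, so Lemma~\ref{l:EL} applies. By ergodicity, as before, each $\lambda_j$ has Haar measure as its last marginal.

Suppose that $\int\Phi\dd\lambda_j\ne0$. Then the character $\Phi$ is trivial on $\Omega_j$, so the annihilator $\Omega_j^\perp\subseteq\fr^k$ contains $(1,\dots,1)$. Take a non-zero $\ba\in\Gamma$ and put $\xi=\zeta^{\ba}$. The group $\Omega_j^\perp$ is stable under multiplication by $(\xi,\xi^2,\dots,\xi^k)^{\pm1}$. The conjugates of $\xi^l$ are $\xi^{\pm l}$, so there is a polynomial $f\in\ZZ[t]$ which vanishes at $\xi,\dots,\xi^{k-1}$ but not at $\xi^k$. It follows that
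\[\Omega_j^\perp\supseteq\{0\}^{k-1}\times B,\qquad B=f(\xi^k)\,\ZZ[\xi^k,\xi^{-k}].\]
Thus $\widehat B$, with its Haar measure, is a factor of $\Omega/\Omega_j$ for the map $T^{\ba}$. By Yuzvinskii's formula \cite{LW}, its entropy is the logarithmic Mahler measure of the primitive minimal polynomial of $\xi^k$. This is positive, since $\xi^k$ is not an algebraic integer, and we have a contradiction to Lemma~\ref{l:EL}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:circle}]
Let $w_J=(2-\ii)^J(3-2\ii)^J$, which is a unit of $\fr$. The set
\[W_J=\{w_J\zeta^{\ba}:\ 0\le a_1,a_2<J\}\]
consists of $J^2$ Gaussian integers of norm $65^J$. Suppose that $\int\Psi_{W_J}\ge\ve$ for every $J$.

For $\chi\in\Omega$ define $\beta_l\in\CC/\fo$ by requiring that $\chi_l(b/w_J^l)=e(\re(\beta_lb))$ for all $b\in\fo$. The map $\chi_l\mapsto\beta_l$ is a continuous surjective homomorphism, and
\[\Phi_J(\chi)=\EE_{w\in W_J}\,e\big(\re(\beta_kw^k+\dots+\beta_1w)\big).\]
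By uniform continuity we can choose $\chi_1,\dots,\chi_{k-1}$ as Borel functions of $\chi_k$, with finitely many values, so that $|\Phi_J(\chi)|\ge\Psi_{W_J}(\beta_k)-\ve/2$. Taking $\chi_k$ to be Haar distributed, we get a probability measure $\lambda^{(J)}$ on $\Omega$ with $\int|\Phi_J|\dd\lambda^{(J)}\ge\ve/2$.

Let $\lambda$ be a limit point of the measures $\EE_{0\le a_1,a_2<J}\,T^{\ba}_*\lambda^{(J)}$. It is invariant, and its last marginal is Haar measure. For fixed $I$ we have
\[\Phi_J=\EE_{0\le a_1,a_2<J}\,\Phi_I\circ T^{\ba}+O(I/J).\]
Hence $\int|\Phi_I|\dd\lambda\ge\ve/2$ for every $I$, contrary to Lemma~\ref{l:disjoint}.
\end{proof}

\section{The family of circles}\label{s:family}

Fix a good point $\h$ and a finite non-empty set $W$ of Gaussian integers of norm $M\ge1$. Put
\[\Lambda=\{\z\in\fo^n:\ F_{i,1}(\h;\z)=0\text{ for all }i\},\qquad
H=\{\z\in\Lambda:\ \F^{\h}(\z)=\mathbf0\}.\]
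Since $\F(\h)=\mathbf0$, a vector $\z\in\fo^n$ lies in $H$ precisely when $\F$ vanishes on the span of $\h$ and $\z$. In particular
\begin{equation}\label{shift}
H+\fo\h=H.
\end{equation}
For $(\y,\z)\in\ZZ^n\times\Lambda$ we expand
\[F_i(\y+u\z+Mu^{-1}\bar\z)=\sum_{|j|\le d_i}u^jE_{i,j}(\y,\z).\]
Here $E_{i,-j}=M^j\overline{E_{i,j}}$ and $E_{i,d_i}=F_i(\z)$. Our family $\cC$ of circles is defined by
\begin{equation}\label{circ}
\F^{\h}(\z)=\mathbf0,\qquad E_{i,0}=N_i,\qquad E_{i,j}=0\quad(0<j<d_i),
\end{equation}
for $i\le R$. We regard the equations for $H$ and $\cC$ as systems of integral forms, by choosing a $\ZZ$-basis of $\Lambda$ and splitting all but the real forms $E_{i,0}$ into real and imaginary parts.

For $w\in W$ the map
\[\pi_w(\y,\z)=\y+w\z+\bar w\bar\z\]
takes $\cC$ to the solutions of \eqref{sys}. We may use $\x=\pi_w(\y,\z)$ in place of $\y$ as a variable, and replace the equations $E_{i,0}=N_i$ by $F_i(\x)=N_i$, without changing $\cC$. Thus both $\pi_w$ and the map $(\y,\z)\mapsto\z$ have the shape considered in Lemma~\ref{l:transfer}. In each case the third system in that lemma describes pairs of circles with the same image.

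In the next section we shall also need the system
\begin{equation}\label{lines}
\F(\x),\qquad\F^{\h}(\z),\qquad F_{i,j}(\x;\z)\quad(i\le R,\ 0<j<d_i),
\end{equation}
which consists of at most $2DR$ forms over $K$ on the space $K^n\times K\Lambda$.

\begin{lemma}\label{l:regular}
The systems defining $H$, $\cC$, and the two kinds of pairs of circles have rank at least $\rho-10R$, as does \eqref{lines}.
\end{lemma}

\begin{proof}
Over $\CC$ we may treat $\z$ and $\bar\z$ as independent variables, and replace the real and imaginary parts of a form by the form and its conjugate. There are at most four such vectors, which we call the $z$-variables. Each is confined to a subspace of codimension at most $R$. By Lemma~\ref{l:rank} it is enough to get rank at least $\rho-2R$ when these restrictions are lifted. Let $f$ be a non-trivial combination of the forms of degree $d$ in one of our systems.

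Suppose first that $f$ involves a form $F_{i,d}(\h;\z)$ with $d_i>d$. Set all the vector variables other than $\z$ equal to zero. Each form arising from an $F_i$ with $d_i=d$ becomes a multiple of $F_i(\z)=F_{i,d}(\h;\z)$. So $f$ becomes a non-trivial combination of members of $\F^{\h}$, and $\rho(f)\ge\rho-2R$ by Lemma~\ref{l:rank}. The same applies if $f$ involves the conjugate of such a form.

Otherwise $f$ involves only forms arising from the $F_i$ with $d_i=d$. Substitute for each vector variable a scalar multiple of one vector $\mathbf t$, denoting the scalars by the corresponding letters. A form arising from $F_i$ becomes $F_i(\mathbf t)$ times a polynomial in the scalars which does not depend on $i$. The term of lowest degree in the $z$-variables in this polynomial is a non-zero multiple of $y^{d-j}z^j$ or $y^{d-j}\bar z^j$, for the relevant $j\in[0,d]$. (We read $x$ for $y$ when $\x$ is the variable in use.)

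For fixed $i$ these monomials are distinct, because the equations shared by a pair of circles are listed only once. The polynomials are therefore linearly independent. For suitable values of the scalars, $f$ thus becomes a non-trivial combination of the $F_i(\mathbf t)$, and $\rho(f)\ge\rho$.
\end{proof}

The first four systems have at most $8DR$ forms each, so by \eqref{rho0} they are regular. Hence Lemma~\ref{l:transfer} applies to all of our projections. We write $\eta_P$ and $\kappa_P$ for the measures attached to $H$ and $\cC$, and $\kappa=\prod_v\kappa_v$ for the limit of $\kappa_P$.

\begin{lemma}\label{l:top}
Let $G_P$ be real forms of degree $k\ge1$ such that $G_P(\h)$ is minor. Then for every continuous function $\Psi$ on $\CC/\fo$ we have
\[\Psi(2G_P(\z))\,\kappa_P\to\Big(\int_{\CC/\fo}\Psi\Big)\kappa.\]
\end{lemma}

\begin{proof}
By approximation we may take $\Psi$ to be a non-trivial character. By Lemma~\ref{l:transfer}(ii) it then suffices to show that $e(\re(mG_P))\eta_P\to0$ for each non-zero $m\in\fo$.

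Suppose instead that the integral of some $\psi\in C_c$ against this measure has modulus at least $2c>0$ along a subsequence. Let $\theta\in\{1,2+\ii\}$. By \eqref{shift} we may replace $\z$ by $\z+tQ\theta\h$ in the sum, for any integers $t$ and $Q$. Since $\psi$ is uniformly continuous, we can fix $Q\in\NN$ and then $\tau>0$ so that, for $1\le t\le\tau P$, omitting this shift in the argument of $\psi$ alters the integral by at most $c$. On averaging over $t$ we find a $\z$, depending on $P$ and $\theta$, with
\[\Big|\sum_{1\le t\le\tau P}e\big(\re(mG_P(\z+tQ\theta\h))\big)\Big|\gg P.\]

We use Weyl's inequality in the following form \cite[Proposition~4.3]{GT}. If $f(t)=\alpha t^k+\dots$ is a real polynomial and $|\sum_{t\le T}e(f(t))|\ge\delta T$, then $\|q\alpha\|\ll_{k,\delta}T^{-k}$ for some positive integer $q\ll_{k,\delta}1$. In our case $\alpha=Q^k\re(m\theta^kG_P(\h))$. So there is a fixed $q$ such that
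\[\|q\re(m\theta^kG_P(\h))\|\ll P^{-k}\]
along the subsequence, for both values of $\theta$. As $(2+\ii)^k$ is not real, the two rational linear forms $\gamma\mapsto\re(m\theta^k\gamma)$ on $\CC=\RR^2$ are independent. Hence $G_P(\h)$ is major, which is a contradiction.
\end{proof}

\section{Local considerations}\label{s:local}

We must now show that there are enough circles to detect any set of positive measure. Following an idea of Koll\'ar \cite{kollar}, we obtain circles close to a given point by smoothing a pair of conjugate lines through it. We assume throughout this section that $\mu\ne0$.

\begin{lemma}\label{l:line}
For $\mu_v$-almost every $\x$ we have $\x\notin\Sigma(\F)$, and the equations
\begin{equation}\label{linex}
\F^{\h}(\z)=\mathbf0,\qquad F_{i,j}(\x;\z)=0\quad(i\le R,\ 0<j<d_i)
\end{equation}
in $\z$ have a nonsingular solution in $\Lambda\otimes_{\ZZ}\QQ_v$.
\end{lemma}

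\begin{proof}
The space $\Lambda\otimes_{\ZZ}\QQ_v$ is the product of the spaces $\Lambda\otimes_{\fo}\LL$, over the completions $\LL$ of $K$ above $v$. We treat each $\LL$ separately. Let $X$ be the variety $\F(\x)=\nu_v$, and let $Z$ consist of the pairs $(\x,\z)$ with $\x\in X$ which satisfy \eqref{linex}. Let $\Sigma'$ be the set where the forms \eqref{lines} have dependent gradients. By Lemmas~\ref{l:sigma} and~\ref{l:regular} its codimension exceeds $\rho-10R-2DR$.

The variety $Z\setminus\Sigma'$ is smooth. By generic smoothness, its projection to $X$ is a submersion over a dense open subset $U$ of $X\setminus\Sigma(\F)$. Thus for $\x\in U$, every singular solution of \eqref{linex} lies in the fibre of $\Sigma'$ over $\x$. Now $X$ has pure codimension $R$. After shrinking $U$, this fibre therefore has codimension greater than
\[\rho-11R-2DR\ge\rho_2(D,2DR).\]
Lemma~\ref{l:brauer} gives a nonsingular solution over $\LL$ for each $\x\in U(\QQ_v)$, and $X\setminus U$ is null by Lemma~\ref{l:null}.
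\end{proof}

For a set $A$ of points, we write $A^W=\bigcap_{w\in W}\pi_w^{-1}(A)$.

\begin{lemma}\label{l:locrec}
If $A\subseteq\ZZ_v^n$ is a Borel set with $\mu_v(A)>0$, then $\kappa_v(A^W)>0$.
\end{lemma}

\begin{proof}
Choose $\x$ in the support of $\mu_v|_A$ as in Lemma~\ref{l:line}, with corresponding solution $\z_0$. For $r\in\QQ_v$ and $j\ge0$ we have
\[E_{i,j}(\y,r\z)=r^j\widetilde E_{i,j}(\y,\z,r),\qquad\widetilde E_{i,j}(\y,\z,0)=F_{i,j}(\y;\z),\]
for certain polynomials $\widetilde E_{i,j}$. Consider the equations
\[\widetilde E_{i,0}=\nu_{v,i},\qquad\F^{\h}(\z)=\mathbf0,\qquad\widetilde E_{i,j}=0\quad(0<j<d_i).\]
They hold at $(\x,\z_0,0)$. Their Jacobian matrix in $(\y,\z)$ at this point is block triangular, and both diagonal blocks have full rank.

Let $\mathbf s$ and $\mathbf t$ be the coordinates of $\y$ and $\z$ complementary to an invertible maximal minor in each block. Then $\mathbf s$ is a system of local coordinates for $\F=\nu_v$ near $\x$. By the implicit function theorem we can solve for $\y$ and $\z$ as analytic functions of $(\mathbf s,\mathbf t,r)$. This is valid for $(\mathbf s,\mathbf t)$ in a product $B\times B'$ of small closed balls, and for small $r$.

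For small $r\ne0$ the pair $(\y,r\z)$ is a nonsingular solution of \eqref{circ} over $\ZZ_v$, with $\nu_v$ in place of $\N$, and $(\mathbf s,\mathbf t)$ are local coordinates there. Its image under $\pi_w$ is a solution of $\F=\nu_v$ near $\x$. The coordinates of the image are $\mathbf s+r\Theta_w(\mathbf s,\mathbf t,r)$, with $\Theta_w$ analytic.

Let $A'$ be the image of $A$ in our chart, so that $A'\cap B$ has positive Haar measure. As $r\to0$ the maps $\mathbf s\mapsto\mathbf s+r\Theta_w$ tend to the identity, uniformly in $\mathbf t$. They are eventually injective, with Jacobian tending to $1$. On approximating $1_{A'}$ by continuous functions we deduce that
\[1_{A'}(\mathbf s+r\Theta_w)\to1_{A'}(\mathbf s)\quad\text{in }L^1(B\times B').\]
So for some small $r\ne0$ there is a set of $(\mathbf s,\mathbf t)$ of positive measure for which all the images lie in $A$. The result now follows from Lemma~\ref{l:HL}(c).
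\end{proof}

\begin{lemma}\label{l:rec}
If $A\subseteq\cA^n$ is a Borel set with $\mu(A)>0$, then $\kappa(A^W)>0$.
\end{lemma}

\begin{proof}
We may take $A$ to be bounded. By Lemma~\ref{l:locrec} every $\kappa_v$ is non-zero. We rescale so that all the $\mu_p$ and $\kappa_p$ are probability measures. By Lemma~\ref{l:HL}(c) this multiplies $\mu$ and $\kappa$ by positive constants. For a finite set $S$ of places containing $\infty$ we write $\mu=\mu_S\times\mu^S$, and similarly for $\kappa$.

Lemma~\ref{l:locrec} extends to $\mu_S$ and $\kappa_S$. Indeed, by Fubini's theorem we can replace points by circles at one place after another, retaining positive measure at each step.

By Lemma~\ref{l:transfer}(i), the image of $\prod_p\kappa_p$ under $\pi_w$ has a density $u$ with respect to $\prod_p\mu_p$. Both are product measures, so $u=u_Su^S$, with each factor of mean $1$. The martingale convergence theorem gives
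\[\|u^S-1\|_1=\|u-u_S\|_1\to0\]
as $S$ increases. Put $\ve=1/(3\#W)$. For large $S$ and all $w\in W$, the image of $\kappa^S$ under $\pi_w$ then differs from $\mu^S$ by at most $\ve$ on every set.

Let $A_S$ be the set of $\x_S$ over which the slice of $A$ has $\mu^S$-measure greater than $1-\ve$. By martingale convergence again, $\mu_S(A_S)>0$ for large $S$, and so $\kappa_S(A_S^W)>0$. Given any point of $A_S^W$ and any $w$, the completions of that point whose image under $\pi_w$ is not in $A$ have $\kappa^S$-measure at most $2\ve$. It follows that $\kappa(A^W)\ge\frac13\kappa_S(A_S^W)>0$.
\end{proof}

\section{Proof of the theorems}\label{s:proof}

\begin{proof}[Proof of Proposition~\ref{p:key}]
If the proposition fails, we may pass to a subsequence along which $e(g_P)\mu_P\to\phi\mu\ne0$, where $\phi$ is a Borel function with $|\phi|\le1$. Choose $a\ne0$ such that
\[A=\{\x:\ |\phi(\x)-a|<|a|/2\}\]
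has positive measure. By Lemma~\ref{l:circle} there is a set $W$ for which $\ve:=\int\Psi_W<|a|/2$. We form the family $\cC$ from $\h$ and $W$.

For fixed $(\y,\z)$, the Laurent polynomial $g_P(\y+u\z+Mu^{-1}\bar\z)$ has $G_P(\z)$ as its coefficient of $u^k$. Since $g_P$ is real, its value at $w\in W$ takes the form $\re(\beta_kw^k+\dots+\beta_0)$, with $\beta_k=2G_P(\z)$. Hence
\begin{equation}\label{dom}
\big|\EE_{w\in W}\,e\big(g_P(\pi_w(\y,\z))\big)\big|\le\Psi_W(2G_P(\z)).
\end{equation}
Lemma~\ref{l:transfer}(ii) shows that $e(g_P\circ\pi_w)\kappa_P\to(\phi\circ\pi_w)\kappa$ for each $w$, while Lemma~\ref{l:top} shows that $\Psi_W(2G_P(\z))\kappa_P\to\ve\kappa$. In the limit \eqref{dom} therefore gives
\[\big|\EE_{w\in W}\,\phi\circ\pi_w\big|\le\ve<|a|/2\]
almost everywhere with respect to $\kappa$. But the left hand side exceeds $|a|/2$ on $A^W$, which has positive measure by Lemma~\ref{l:rec}. This contradiction proves the proposition.
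\end{proof}

We now remove the terms of $g$ one degree at a time.

\begin{proof}[Proof of Theorem~\ref{t:main}]
We claim that if $g_P$ has degree at most $k$ and $e(g_P)\mu_P\not\to0$, then there is a constant $C$ such that $g_P$ is $C$-structured on $X(P,\N)$ along a subsequence. We argue by induction on $k$, the case $k=0$ being trivial.

Pass to a subsequence along which $e(g_P)\mu_P$ has a non-zero limit, and take $\h_1,\dots,\h_m$ from Lemma~\ref{l:good}. We apply Proposition~\ref{p:key} to each of these in turn. This gives a further subsequence, and a fixed $q\in\NN$, for which $qG_P(\h_j)\in\fo+O(P^{-k})$ for all $j$. Lemma~\ref{l:good} then yields
\[G_P(\x)=\frac{a_P(\x)}{q'}+s_P(\x/P)+\sum_ib_{i,P}(\x)F_i(\x).\]
Here $q'$ is fixed, $a_P$ is integral, $s_P$ has bounded coefficients, and every term is a form of degree $k$. The polynomial
\[g'_P(\x)=g_P(\x)-\frac{a_P(\x)}{q'}-s_P(\x/P)-\sum_ib_{i,P}(\x)(F_i(\x)-N_i)\]
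therefore has degree less than $k$.

We may assume that $a_P$ is constant modulo $q'$ and that $s_P$ converges. On the solutions of \eqref{sys} we then have $e(g_P(\x))=e(g'_P(\x))\psi_P(\x_P)$, where the $\psi_P$ are continuous functions on $\cA^n$ which converge uniformly on compact sets. Hence $e(g_P')\mu_P\not\to0$, and the claim follows from the induction hypothesis.

Suppose now that the theorem fails for some $k$ and $\delta$. For each $C\in\NN$ there is then a triple $(P,\N,g)$ satisfying the hypothesis, with $g$ not $C$-structured. Reducing coefficients modulo one shows that every $g$ is $P^k$-structured, so $P\to\infty$ with $C$. Since $X(P,\N)$ is non-empty, $\N_P$ stays in a compact set, and we may assume that it converges. By \eqref{sharp} we have $e(g)\mu_P\not\to0$, and the claim gives a contradiction.
\end{proof}

For the other two theorems, let $g$ be a fixed non-constant polynomial whose leading form $G$ is not congruent modulo $(F_1,\dots,F_R)$ to a rational form. By Lemma~\ref{l:good} there is a good $\h$ with $G(\h)\notin K$. The constant sequence $mG(\h)$ is then minor for each integer $m\ne0$. If $g_0\in\QQ[\x]$ then $e(mg_0)$ is periodic, and so extends to a continuous function on $\cA^n$. Proposition~\ref{p:key} therefore gives
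\begin{equation}\label{irr}
e(m(g+g_0))\mu_P\to0,\qquad(m\ne0).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:definite}]
Take $n_0(d)=\rho_0(d,1)$ and $P=N^{1/d}$. It is enough to treat sequences along which $N_P$ has a limit $\nu$. The measures $\mu_P$ are supported in one compact set. By \eqref{irr} and Weyl's criterion we need only show that $\mu\ne0$, and for this it suffices that $F=\nu_v$ has a nonsingular solution in $\ZZ_v^n$ for each $v$.

There is a solution by compactness, since each $N$ is represented by $F$. If $\nu_v\ne0$ it is nonsingular, by Euler's identity. If $\nu_v=0$ then $v$ is finite, and we appeal to Lemma~\ref{l:brauer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fixed}]
If $g$ lies in the displayed set then it takes finitely many values modulo one on the solutions of \eqref{sys}. Suppose that it does not, and choose $g'$ of least degree in
\[g+\QQ[\x]+(F_1-N_1,\dots,F_R-N_R).\]
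Then $g'$ is non-constant. Its leading form is not congruent modulo $(F_1,\dots,F_R)$ to a rational form, since otherwise we could lower the degree. By \eqref{irr} and \eqref{sharp}, the sum of $e(mg(\x))$ over $X(P,\N)$ is $o(P^{n-\cD})$ for every $m\ne0$.

Here $\nu=(\mathbf0,\N)$. Our local hypotheses and Lemma~\ref{l:HL} therefore give $\#X(P,\N)\gg P^{n-\cD}$, and Weyl's criterion completes the proof.
\end{proof}

\end{document}
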